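\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\RF}{\mathrm{RF}}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}
\title{A complete link-homotopy invariant for surface-links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Audoux, Meilhan and Yasuhara showed that non-repeated Milnor invariants of surface-links are link-homotopy invariants. For closed surfaces, we extend the underlying reduced peripheral system to a complete invariant. We deduce that the vanishing of these Milnor invariants forces link-homotopy triviality for $n$-component surface-links if and only if $n\le3$. Applications include the classification of link maps of three $2$-spheres in $S^4$, and a proof of a conjecture of Bartels and Teichner.
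\end{abstract}

\maketitle

\section*{Introduction}

Milnor's invariants with distinct indices decide whether a link in $S^3$ is link-homotopically trivial \cite{Mil}. Less is known one dimension higher. Embedded links of $2$-spheres in $S^4$ are always link-homotopically trivial \cite{BT}, and link maps of two $2$-spheres are classified by Kirk's invariant \cite{Kirk,ST}. For three or more spheres, invariants were constructed in \cite{Sti,AMY2}, but no classification seems to be known.

For surfaces of any genus, Audoux, Meilhan and Yasuhara \cite{AMY} extracted Milnor invariants from the peripheral system, and proved that the non-repeated ones are link-homotopy invariants. At the end of \cite[\S4.3]{AMY} they ask about the converse: is a surface-link with vanishing non-repeated Milnor invariants link-homotopically trivial? Further link-homotopy invariants have recently been obtained from quandles \cite{Mar}.

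In this paper we determine what must be added to the reduced peripheral system $\cP$ in order to obtain a complete invariant. We associate to $\cP$ a $2$-connected space $Y$. A surface-link with system $\cP$ defines an element of the finitely generated abelian group $\pi_4(Y)$, by a Pontryagin--Thom construction. Circles of double points in a link-homotopy change this element by an explicit subgroup $\cN$. We prove that this is the only change, and that no further obstruction exists (Proposition \ref{exact} and Theorem \ref{main}).

\begin{theo*}
Two closed surface-links are link-homotopic if and only if their reduced peripheral systems can be identified in such a way that they define the same element of $\pi_4(Y)/\cN$.
\end{theo*}

Surface-link maps are classified in the same way, once their self-intersection numbers are included. When the non-repeated Milnor invariants vanish, we identify $\pi_4(Y)/\cN$ with a homology group $\cH_n$ of an explicit complex of finitely generated free abelian groups (Theorem \ref{trivial}). This has the following consequences.
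\begin{itemize}
\item The question of \cite{AMY} has a positive answer for $n\le 3$ components, in any genus, and a negative answer for every $n\ge4$ (Theorem \ref{converse}).
\item Self-intersection numbers classify link maps of $n$ spheres in $S^4$ if and only if $n\le3$ (Corollary \ref{kirk}). For $n=2$ this is a new proof of the theorem of Schneiderman and Teichner \cite{ST}. For $n=3$ it says that Stirling's invariant \cite{Sti} is complete.
\item A link map of spheres in which all components but one are embedded is link-homotopically trivial (Theorem \ref{conj}). This was conjectured in \cite{BT}, and was known for two components.
\end{itemize}
We do not treat surfaces with boundary. Also, $\pi_4(Y)/\cN$ is reduced to algebra only for the trivial system, and we do not compute $\cH_n$ exactly for $n\ge4$.

Section \ref{s1} constructs $Y$, and Section \ref{s2} proves the classification. Section \ref{s3} treats vanishing Milnor invariants and discusses related work. The applications are in Section \ref{s4}. Two algebraic propositions are proved last, in Section \ref{s5}.

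\subsection*{Definitions and Conventions}
Manifolds are smooth, compact and oriented, and $\Sigma=\sqcup_{i=1}^n\Sigma_i$ is a closed surface with $n$ components. A \emph{surface-link map} is a map $\Sigma\to S^4$ whose components have disjoint images. A \emph{surface-link} is an embedded one, and a \emph{link map} is one whose components are spheres. A \emph{link-homotopy} is a homotopy through surface-link maps; the unparametrized notion of \cite{AMY} is recovered by letting diffeomorphisms of $\Sigma$ act. The \emph{trivial} surface-link bounds disjoint standard handlebodies in $S^3\subset S^4$.

After cusp moves, a surface-link map is a generic immersion whose components have normal Euler number $0$. We always assume this; it is automatic for embeddings. We write $g\cdot a=gag^{-1}$, and identify $H_k(A)$ with $\Lambda^kA$ for a free abelian group $A$.

We use the following three results.
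\begin{itemize}
\item \cite[Thm.~5]{BT}; see also \cite{BPT}. If a map $\Sigma\times I\to S^4\times I$ keeps the components disjoint, and the preimage of $S^4\times\{t\}$ is $\Sigma\times\{t\}$ for $t=0,1$, then its two ends are link-homotopic.
\item \cite{Sta}. A group homomorphism that is bijective on $H_1$ and surjective on $H_2$ induces isomorphisms on all lower central quotients.
\item \cite{Mil}. A link in $S^3$ whose reduced longitudes are trivial is link-homotopically trivial.
\end{itemize}

\section{Reduced peripheral systems and their classifying spaces}\label{s1}

\subsection{The reduced group of an immersion}
Let $W$ be one of $S^3$, $S^4$, $D^4$, $D^5$, $S^4\times I$. Let $v\colon\sqcup_{i=1}^nV_i\to W$ be a generic proper immersion of codimension $2$, where the $V_i$ are connected and have disjoint images. The double points form a submanifold $\Delta$ of codimension $4$. Let $W^\circ$ be the exterior of $\Delta$, let $V_i^\circ$ be the part of $V_i$ in $W^\circ$, and let $X$ be the exterior of the $V_i^\circ$ in $W^\circ$. Since $H_1(W^\circ)=H_2(W^\circ)=0$, the meridians form a basis of $H_1(X)$. Hence the normal circle bundle of $V_i^\circ$ has a preferred trivialization $V_i^\circ\times S^1$, whose push-offs have linking number $0$ with $V_i$.

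The \emph{reduced group} $G(v)$ is the quotient of $\pi_1(X)$ by all commutators of two meridians of the same component. Choose one meridian $x_i$ for each $i$, and let $A_i$ be its normal closure, which is abelian. The group $G(v)$ is nilpotent and generated by the $x_i$ \cite[\S2]{BT}. Put $Q_i=G(v)/A_i$. Small loops of $V_i^\circ$ around $\Delta$ push off to $i$-th meridians, so push-off defines the \emph{reduced longitude map} $\lambda_i\colon\pi_1(V_i)\to Q_i$.

Let $P_i(v)$ be the preimage in $G(v)$ of the image of $\lambda_i$. Every $p\in P_i(v)$ commutes with $x_i$, and so defines a torus class $x_i\wedge p\in H_2(G(v))$.

\begin{lemma}\label{H2}
The classes $x_i\wedge p$, for $1\le i\le n$ and $p\in P_i(v)$, generate $H_2(G(v))$.
\end{lemma}
\begin{proof}
The map $\bigoplus_iH_1(V_i^\circ)\cong H_3(W^\circ,X)\to H_2(X)$ is onto. So the image of $H_2(\pi)$, where $\pi=\pi_1(X)$, is generated by such classes. If $R$ is the kernel of $\pi\to G(v)$, then $H_2(\pi)\to H_2(G(v))\to R/[\pi,R]$ is exact. The last group is generated by commutators of $x_i$ with $i$-th meridians $m$, and these are the images of the classes $x_i\wedge m$.
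\end{proof}

\begin{lemma}\label{iso}
Let $v_0$ be the restriction of $v$ to a boundary sphere of $W$. Suppose that each $V_i$ meets this sphere in a connected manifold whose fundamental group surjects onto $\pi_1(V_i)$. Then $G(v_0)\to G(v)$ is an isomorphism.
\end{lemma}
\begin{proof}
The map is onto, and bijective on $H_1$. It sends $P_i(v_0)$ onto $P_i(v)$, so it is onto on $H_2$ by Lemma \ref{H2}. Both groups are nilpotent, and Stallings' theorem applies.
\end{proof}

\subsection{The space $Y$}
Fix the reduced peripheral system $\cP=(G,x_i,\lambda_i\colon\Gamma_i\to Q_i)$ of some surface-link map, where $\Gamma_i$ is the fundamental group of its $i$-th component. The system of the trivial link of spheres is denoted by $\cP_0$. Its group is the reduced free group $\RF_n$, and its groups $\Gamma_i$ are trivial.

Put $P_i=G\times_{Q_i}\Gamma_i$. This group contains $A_i$, and $x_i$ is central in it. Thus $P_i=P_i^0\times\langle x_i\rangle$, where $P_i^0$ is the kernel of the $i$-th linking number. Write $B_i=BP_i^0$, so that $B_i\times S^1=BP_i$ maps to $BG$. Gluing along these maps, define
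\[ Y=BG\cup\bigsqcup_{i=1}^n B_i\times D^2 . \]

\begin{lemma}\label{conn}
The space $Y$ is $2$-connected and its homotopy groups are finitely generated.
\end{lemma}
\begin{proof}
The gluing kills the $x_i$, so $\pi_1(Y)=1$. We have $H_k(Y,BG)=\bigoplus_iH_{k-2}(B_i)$. The boundary map to $H_{k-1}(G)$ is bijective for $k=2$, and onto for $k=3$ by Lemma \ref{H2}. Hence $H_2(Y)=0$. The group $G$ is finitely generated nilpotent, and $P_i^0$ is an extension of $\Gamma_i$ by a finitely generated abelian group. So the homology groups of $Y$ are finitely generated, and Serre's theorem concludes.
\end{proof}

\subsection{$\cP$-links and markings}
A map $F$ from a manifold to $Y$ is \emph{transverse} if each $F^{-1}(B_i\times D^2)$ is a tubular neighbourhood $V_i\times D^2$ of a proper submanifold, on which $F$ is the product of a map $V_i\to B_i$ with the identity. Any map can be made transverse by a homotopy, relative to a part of the boundary where it is already transverse.

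\begin{defi}
A \emph{Hopf map of colour $i$} is a transverse map $S^3\to Y$ such that $V_j=\emptyset$ for $j\ne i$, and $V_i$ is a Hopf link whose components are null-homotopic in $B\Gamma_i$.

A \emph{$\cP$-link} in $W$ consists of a proper submanifold $\Delta$ of codimension $4$ and a transverse map $F\colon W^\circ\to Y$ on its exterior, which restricts to a locally trivial family of Hopf maps on the normal sphere bundle of $\Delta$. It is \emph{embedded} if $\Delta=\emptyset$.
\end{defi}

Coning off the Hopf links gives a generic immersion $v\colon\sqcup V_i\to W$. The $V_i$ have disjoint images but may be disconnected.

\begin{lemma}\label{tube}
Any $\cP$-link can be modified, by a homotopy of $F$ supported away from $\partial W^\circ$, so that each $V_i$ is nonempty and connected.
\end{lemma}
\begin{proof}
A homotopy of $F$ inserts a small unknotted sphere in each $V_i$. Then $\pi_1(X)\to G$ is onto, since its image contains a conjugate of each $x_i$ and $G$ is nilpotent. Call an arc in $X$ with ends on $V_i^\circ\times\{1\}$ \emph{admissible} if its image is homotopic in $BG$, relative to its ends, to a path in $B_i\times\{1\}$. Adding a tube to $V_i$ along an admissible arc is realized by a homotopy of $F$, as usual for ambient surgery on a transverse preimage. By surjectivity, any two components of $V_i$ are joined by an admissible arc.
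\end{proof}

Now let $v$ be an immersion with connected $V_i$, and fix epimorphisms $e_i\colon\pi_1(V_i)\to\Gamma_i$. A \emph{marking} of $v$ is a choice of meridians, with their basing paths, and of an isomorphism $G(v)\to G$ that sends them to the $x_i$ and turns the $i$-th longitude map into $\lambda_i\circ e_i$.

A marking gives compatible homomorphisms $\pi_1(X)\to G$ and $\pi_1(V_i^\circ\times S^1)\to P_i$. Since $BG$ and $B_i$ are aspherical, it defines a $\cP$-link, uniquely up to homotopy. In the situation of Lemma \ref{iso}, a marking of $v_0$ extends to $v$ as soon as each $e_i$ factors through $\pi_1(V_i)$.

For $\cP=\cP_0$, an immersion has a marking if and only if its reduced longitudes are trivial. Indeed, in that case $\RF_n\to G(v)$ is an isomorphism by Lemma \ref{H2} and Stallings' theorem. For surface-link maps, this condition is equivalent to the vanishing of all non-repeated Milnor invariants, by the presentation of $G(v)$ in \cite[\S4.2]{AMY} and the injectivity of the reduced Magnus expansion \cite{Mil}. Finally, every $\cP_0$-link with connected $V_i$ comes from a marking, since $G(v)\to\RF_n$ is then inverse to a surjection $\RF_n\to G(v)$.

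\section{Bordism and link-homotopy}\label{s2}

\subsection{The bordism group}
Let $\Omega(\cP)$ be the set of $\cP$-links in $S^4$, modulo $\cP$-links in $S^4\times I$. As for $\pi_4(Y)$, connected sum makes it an abelian group, with inverses given by reflection.

Let $\cS_i$ be the set of double cosets $\lambda_i(\Gamma_i)\backslash Q_i/\lambda_i(\Gamma_i)$, modulo inversion. The exterior of a Hopf link is $T^2\times I$. A Hopf map of colour $i$ is therefore determined, up to deformation, by its linking number $\pm1$ and by the element $g\in G$ read along the $I$ factor. This element is defined up to inversion and multiplication by $P_i$ on both sides, that is, in $\cS_i$. Every $g$ occurs, because $x_i$ commutes with $g\cdot x_i$. Counting double points with their signs gives a homomorphism
\[ \sigma\colon\Omega(\cP)\to\bigoplus_i\Z[\cS_i], \]
which is well defined because a double arc of a bordism joins two points whose contributions cancel. For a marked surface-link map, the $i$-th coordinate of $\sigma$ is Wall's self-intersection number of the $i$-th component in the complement of the others, with coefficients in $Q_i$. Let $h\colon\bigoplus_i\Z[\cS_i]\to\pi_3(Y)$ send each generator to the corresponding positive Hopf map.

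A \emph{Hopf family} is a locally trivial family $S^1\times S^3\to Y$ of Hopf maps. Attach a $2$-handle to $S^1\times D^4$ along $S^1\times\{\mathrm{pt}\}$, with either framing, and extend the map over the handle, using $\pi_1(Y)=1$. The result is a $\cP$-link in $D^5$ whose boundary is a map $S^4\to Y$. Let $\cN\subset\pi_4(Y)$ be the subgroup generated by all these maps.

\begin{prop}\label{exact}
There is an exact sequence
\[ 0\to\pi_4(Y)/\cN\to\Omega(\cP)\xrightarrow{\ \sigma\ }\bigoplus_i\Z[\cS_i]\xrightarrow{\ h\ }\pi_3(Y). \]
\end{prop}
\begin{proof}
Elements of $\pi_4(Y)$ are represented by embedded $\cP$-links, and the generators of $\cN$ bound by construction. Conversely, in a bordism between embedded $\cP$-links, $\Delta$ is a union of circles. These bound disjoint embedded discs, whose neighbourhoods are $5$-balls of the kind just described. The map $F$ is defined outside these balls, so the two ends differ by an element of $\cN$.

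If $\sigma$ vanishes on a $\cP$-link, its double points cancel in pairs. Join the paired points by disjoint arcs, pushed into $S^4\times I$, and place a family of Hopf maps along each arc. The rest of the exterior of the arcs is obtained by adding one $2$-handle per arc, over which $F$ extends. This gives a bordism to an embedded $\cP$-link.

Finally, finitely many Hopf maps sum to zero in $\pi_3(Y)$ if and only if they extend over a punctured $4$-sphere.
\end{proof}

\subsection{The classification theorem}
We consider surface-link maps of $\Sigma$ in either of two settings:
\begin{enumerate}
\item[(a)] $\cP$ is the system of a surface-link map of $\Sigma$, and $e_i$ is the identity;
\item[(b)] $\cP=\cP_0$.
\end{enumerate}
A marked surface-link map $f$ has a class $[f]\in\Omega(\cP)$. If $f$ is embedded, this class lies in $\pi_4(Y)/\cN$. More generally, if $\sigma(f)=\sigma(f')$, then $[f]-[f']$ lies in $\pi_4(Y)/\cN$.

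\begin{theo}\label{main}
Let $f$ be a marked surface-link map. A surface-link map $f'$ is link-homotopic to $f$ if and only if it has a marking such that $[f']=[f]$.
\end{theo}
\begin{proof}
Consider the track $\Sigma\times I\to S^4\times I$ of a link-homotopy. The Stiefel manifold $V_{5,3}$ is simply connected with $\pi_2=\Z$. The only obstruction to deforming the $i$-th component of the track to an immersion, relative to the boundary, is half the difference of the normal Euler numbers of its ends. This is zero. By Hirsch's theorem \cite{Hir}, the track is $C^0$-approximated by a generic immersion, whose components are still disjoint. By Lemma \ref{iso}, applied at both ends, the marking of $f$ extends over this immersion and restricts to a marking of $f'$. Thus $[f']=[f]$.

Conversely, take a $\cP$-link in $W=S^4\times I$ between $f$ and $f'$. By Lemma \ref{tube}, we may assume that each $V_i$ is connected. The composite $G(f)\to G(v)\to G$ is an isomorphism and the first map is onto, so $G(v)\cong G$.

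\emph{Step 1: making $\pi_1(X)$ equal to $G$.} The group $G$ is finitely presented. So the kernel of $\pi_1(X)\to G$ is normally generated by finitely many commutators of some $x_i$ with an $i$-th meridian $m$. For each of them, an arc representing $mx_i^{-1}$ is admissible, since this element maps to $A_i\cap P_i^0$. By van Kampen's theorem, a tube along this arc adds exactly the relation $m\cdot x_i=x_i$. After adding these tubes we have $\pi_1(X)=G$. It follows that
\[ W_i:=W\setminus\textstyle\bigcup_{j\ne i}v(V_j) \]
has fundamental group $Q_i$.

\emph{Step 2: attaching discs.} The map $V_i^\circ\to B_i$ induces an epimorphism $\pi_1(V_i)\to\Gamma_i$. Its kernel is normally generated by finitely many loops. Attach $2$-cells along them, obtaining a complex $Z_i\supset V_i$ with $\pi_1(Z_i)=\Gamma_i$. The push-offs of these loops lie in $A_i$, so they are null-homotopic in $W_i$. Hence $v$ extends to a map $Z_i\to W_i$. Since $2+2<5$, we may assume that the $2$-cells of different colours are disjoint. The complexes $Z_1,\dots,Z_n$ then have disjoint images in $W$.

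\emph{Step 3: the two inclusions $j_0,j_1\colon\Sigma_i\to Z_i$ are homotopic.} Both induce $e_i$ up to conjugation, so they can be made to agree on the $1$-skeleton. Since $e_i$ is onto, the remaining obstruction lies in
\[ H^2(\Sigma_i;\pi_2Z_i)\cong H_0(\Gamma_i;\pi_2Z_i). \]
Its image in $H_2(Z_i)$ is $j_{0*}[\Sigma_i]-j_{1*}[\Sigma_i]$, which vanishes because of $V_i$. The sequence
\[ H_3(\Gamma_i)\to H_0(\Gamma_i;\pi_2Z_i)\to H_2(Z_i) \]
is exact and $H_3(\Gamma_i)=0$. So the obstruction is zero.

These homotopies give maps $\Sigma_i\times I\to W$ with disjoint images, from $f$ to $f'$. After adding collars to $W$, \cite[Thm.~5]{BT} provides a link-homotopy.
\end{proof}

\section{The case of vanishing Milnor invariants}\label{s3}

From now on $\cP=\cP_0$ and $G=\RF_n$. Thus $Q_i\cong\RF_{n-1}$ is torsion-free, $A_i$ is free abelian, and $B_i\times S^1=BA_i$.

\subsection{The group $\cH_n$}
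Let $J$ be the augmentation ideal of $\Z[G]$, and let $J_i$ be the kernel of $\Z[G]\to\Z[Q_i]$. The normalized bar complex $\mathbb B$ of $G$ has $\mathbb B_k=J^{\otimes k}$. Let $D_i$ be the subcomplex spanned by the tensors $a_1\otimes\dots\otimes a_k$ with $a_t\in J\cap J_i^{m_t}$ and $\sum_t m_t\ge3$.

\begin{defi}
We set $D=D_1+\dots+D_n$ and $\cH_n=H_4(\mathbb B/D)$.
\end{defi}

We will see in Section \ref{s5} that $\mathbb B/D$ is free of finite rank.

\begin{theo}\label{trivial}
There is an exact sequence
\[ 0\to\cH_n\to\Omega(\cP_0)\xrightarrow{\ \sigma\ }\bigoplus_i\Z[Q_i]/(g-g^{-1})\xrightarrow{\ h\ }H_3(Y)\to0, \]
in which $\cH_n\cong\pi_4(Y)/\cN$ is the subgroup of classes of marked surface-links.
\end{theo}

\begin{prop}\label{values}
We have $\cH_n=0$ for $n\le3$, while $\cH_4$ contains $(\Z/2)^2$.
\end{prop}

To prove Theorem \ref{trivial} we use the relative group
\[ \cR=H_4(Y,\sqcup_i B_i\times D^2)=H_4(BG,\sqcup_iBA_i). \]
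For $g\in G$, the map $BA_i\to BG$ is homotopic, along the loop $g$, to its composite with conjugation by $g$. The track of this homotopy on a class $\omega\in\Lambda^3A_i=H_3(A_i)$ is an element $[g;\omega]\in\cR$, which we call a \emph{cylinder} of colour $i$. It is additive in $\omega$, its boundary is $g\cdot\omega-\omega$, and
\begin{equation}\label{cocycle}
[gg';\omega]=[g;g'\cdot\omega]+[g';\omega].
\end{equation}

\begin{prop}\label{theta}
There is an epimorphism $\theta\colon\cR\to\cH_n$ whose kernel is generated by the cylinders.
\end{prop}

The proofs of Propositions \ref{values} and \ref{theta} are postponed to Section \ref{s5}.

\subsection{Proof of Theorem \ref{trivial}}

\begin{lemma}\label{pi3}
The Hopf maps generate $\pi_3(Y)=H_3(Y)$.
\end{lemma}
\begin{proof}
By Lemma \ref{tube}, any element is represented by a marked $n$-component link in $S^3$. Its reduced longitudes are trivial. By Milnor's theorem it bounds disjoint, generically immersed discs in $D^4$. The marking extends over these discs, by Lemma \ref{iso}. So our element is the sum of the Hopf maps at their double points.
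\end{proof}

\begin{lemma}\label{H4}
The composite $H_4(Y)\to\cR\to\cH_n$ is onto, and its kernel is generated by the fundamental classes of Hopf families.
\end{lemma}
\begin{proof}
The conjugates of $x_i$ span $A_i$. So the conjugates of $x_i\wedge\Lambda^{k-1}A_i$ span $\Lambda^kA_i$. For $k=4$, this shows that $H_4(A_i)\to H_4(Y)$ is zero, because conjugation acts trivially on $H_4(G)$ and $x_i\wedge\Lambda^3A_i$ bounds in $B_i\times D^2$. By the sequence of the pair, $H_4(Y)$ is then the subgroup of $\cR$ of classes with boundary in $\bigoplus_iM_i$, where $M_i=x_i\wedge\Lambda^2A_i$. For $k=3$, it shows that any element of $\cR$ can be moved into $H_4(Y)$ by adding cylinders. This gives surjectivity.

Consider a Hopf family of colour $i$. If its monodromy preserves each component of the Hopf link, its exterior is homotopy equivalent to $T^3\times I$, and its class is a cylinder. Otherwise, the boundary of the exterior is connected. The fundamental group of this boundary has index $2$ in that of the exterior, and maps into $A_i$. As $Q_i$ is torsion-free, the whole exterior lifts to $BA_i$, and the class is zero. So Hopf families lie in the kernel.

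Conversely, write $x=x_i$, and call the cylinders $[g;x\wedge(g^{-1}\cdot x)\wedge a]$, with $a\in A_i$, \emph{special}. Such a cylinder is represented by $T^2\times S^1\times I$. The first circle of $T^2$ maps to $x$ at one end, and the second circle maps to $x$ at the other end. Filling in these two circles gives a Hopf family. By Proposition \ref{theta}, it remains to show that a sum $c$ of cylinders of colour $i$, with $\partial c\in M_i$, is a sum of special ones.

We work modulo special cylinders. For $\omega=(g_1\cdot x)\wedge(g_2\cdot x)\wedge(g_3\cdot x)$, equation \eqref{cocycle} gives
\[ [g_2;g_2^{-1}\cdot\omega]-[g_1;g_1^{-1}\cdot\omega]=[g_1^{-1}g_2;\,g_2^{-1}\cdot\omega]\equiv0 . \]
Hence $(g_1,g_2,g_3)\mapsto[g_1;g_1^{-1}\cdot\omega]$ extends to an antisymmetric trilinear function on $\Z[G]$. In its last two variables, it is alternating and factors through $\Z[G]\to A_i$. It therefore defines a homomorphism $\kappa$ on $\Lambda^3A_i$, with $\kappa(g\cdot\omega_0)\equiv[g;\omega_0]$ for $\omega_0\in M_i$. In particular $\kappa(M_i)\equiv0$. By \eqref{cocycle}, we have $\kappa(g\cdot\omega-\omega)\equiv[g;\omega]$ for all $g$ and $\omega$. Thus $c\equiv\kappa(\partial c)\equiv0$.
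\end{proof}

\begin{proof}[Proof of Theorem \ref{trivial}]
Since $Y$ is $2$-connected, Whitehead's exact sequence shows that $\pi_4(Y)\to H_4(Y)$ is onto, with kernel $\pi_3(Y)\circ\eta$. Here $\eta$ generates $\pi_4(S^3)$. By Lemma \ref{pi3}, this kernel is generated by the classes $\alpha\circ\eta$, where $\alpha$ is a Hopf map. These lie in $\cN$: for the constant family $S^1\times S^3\to S^3\xrightarrow{\alpha}Y$, the two framings of the $2$-handle give $0$ and $\alpha\circ\eta$. So $\pi_4(Y)/\cN\cong\cH_n$, by Lemma \ref{H4}. The exact sequence now follows from Proposition \ref{exact} and Lemma \ref{pi3}. By Lemma \ref{tube}, every element of $\pi_4(Y)$ is the class of a marked surface-link.
\end{proof}

\subsection{Relation to previous works}
The space $Y$ is a variant of the mapping cones of Orr \cite{Orr} and Cochran \cite{Coc}, which go back to Sato's use of $\pi_4(S^2)$ for semi-boundary links \cite{Sato}. A version of Orr's construction over $\RF_n$ was proposed in \cite[\S4.3]{AMY}. Here we add the spaces $B_i$, which allow nontrivial longitudes, and we divide by $\cN$.

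The idea of making the group of a singular concordance equal to the reduced group comes from \cite{BT}. So does the use of the Bousfield--Kan theorem in Section \ref{s4}. Singular surgery was applied to boundary link maps by Teichner \cite{Tei}. For $\RF_n$, Lemma \ref{H2} is due to Freedman and Teichner \cite{FT}. The comparison of group and Lie ring homology in Section \ref{s5} follows the approach of Igusa and Orr \cite{IO} to free nilpotent groups.

\section{Applications}\label{s4}

Any marking of the trivial surface-link extends over its handlebodies, pushed into $D^5$, by Lemma \ref{iso}. By Theorem \ref{main}, a marked surface-link map $f$ is therefore link-homotopically trivial if and only if $[f]=0$ in $\Omega(\cP_0)$.

\subsection{When Milnor invariants detect triviality}

\begin{theo}\label{converse}
A closed surface-link with at most three components is link-homotopically trivial if and only if its non-repeated Milnor invariants vanish. For every $n\ge4$, there is a closed $n$-component surface-link whose non-repeated Milnor invariants vanish and which is not link-homotopically trivial.
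\end{theo}
\begin{proof}
Necessity is the invariance theorem of \cite{AMY}. If the invariants vanish, the surface-link has a marking, and its class lies in $\cH_n$. This group is zero for $n\le3$. For $n=4$, a nonzero element of $\cH_4$ is represented by a marked surface-link, which is the required example. For $n>4$, add split unknotted spheres.
\end{proof}

\subsection{Link maps}
Every link map has a marking, determined by a choice of meridians. Theorems \ref{main} and \ref{trivial} thus classify link maps of any number of spheres, by $\sigma$ and a difference class in $\cH_n$.

\begin{cor}\label{kirk}
For $n\le3$, two $n$-component link maps are link-homotopic if and only if they have the same $\sigma$ for some choices of meridians. For every $n\ge4$, there is a link map with $\sigma=0$ that is not link-homotopically trivial.
\end{cor}
\begin{proof}
The first claim follows from $\cH_n=0$. For the second, take the surface-link $L$ of Theorem \ref{converse}. Finger moves on the components other than $L_1$ reduce the fundamental group of their complement to $Q_1$. Then $L_1$ is trivial on $\pi_1$, so it is homotopic in this complement to a map that factors through the degree one collapse $\Sigma_1\to S^2$. Repeat this for each component, performing any later finger moves on the spheres already obtained. We find that $L$ is link-homotopic to a link map $f$ with small trivial handles added. Then $f$ is nontrivial, since $L$ is, and $\sigma(f)=\sigma(L)=0$.
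\end{proof}

\subsection{A conjecture of Bartels and Teichner}

\begin{theo}\label{conj}
If $f_1,\dots,f_{n-1}$ are embeddings, then the link map $f=f_1\sqcup\dots\sqcup f_n$ is link-homotopically trivial.
\end{theo}
\begin{proof}
Let $\Phi$ be the free group on $x_1,\dots,x_{n-1}$, let $N_k=\Phi/\Phi_k$ be its lower central quotients, and put $A=A_n$. For $k\ge n$, the group $N_k$ maps onto $Q_n$, and $G\times_{Q_n}N_k=A\rtimes N_k$.

The map $H_*(\Phi)\to\{H_*(N_k)\}_k$ is a pro-isomorphism, by a theorem of Bousfield and Kan \cite{BK}; see \cite[Thm.~3]{BT}. The same holds with coefficients in $\Lambda^qA$, which has a finite filtration with trivial, free abelian quotients. By the Hochschild--Serre spectral sequence,
\[ H_4(A\rtimes\Phi,A)\to\{H_4(A\rtimes N_k,A)\}_k \]
is a pro-isomorphism. The left-hand group is generated by cylinders, since $\Phi$ is free. We may therefore fix $k\ge n$ such that $\theta$ vanishes on the image of $H_4(A\rtimes N_k,A)$ in $\cR$.

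Let $X'$ be the exterior of $f_1\sqcup\dots\sqcup f_{n-1}$. Relative to a wedge of meridians, it has no homology in degrees $\le2$. By Stallings' theorem, $\pi_1(X')$ maps onto $N_k$. Since $N_k$ is torsion-free nilpotent, \cite[Prop.~2.10]{COT} shows that this relative homology also vanishes with coefficients in the skew field of fractions of $\Z[N_k]$. Hence $H_2(X';\Z[N_k])$ is a torsion module, and the equivariant intersection number of $f_n$ with itself is zero.

The normal Euler number of $f_n$ is $0$, and $N_k$ has no element of order $2$. So the double points of $f_n$ can be paired, with opposite signs and with Whitney circles that are trivial in $N_k$. Remove each pair by a tube along one arc of its Whitney circle. This replaces $f_n$ by an embedded surface $S\subset X'$ with $\pi_1(S)\to N_k$ trivial. The resulting surface-link $L$ has trivial reduced longitudes, hence a marking. The trace of the tubing is a generic immersion in $S^4\times I$, and $\pi_1(S)$ surjects onto the fundamental group of its last component. So the marking extends over the trace, and $[f]=[L]$.

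The group of $L$ maps to $A\rtimes N_k$, and the boundary component $S\times S^1$ of its exterior maps into $BA$. The other boundary components are copies of $S^2\times S^1$. Fill them with copies of $D^3\times S^1$, which map into the $BA_i$. This shows that the class of $L$ in $\cR$ comes from $H_4(A\rtimes N_k,A)$. Hence $[L]=0$ in $\cH_n$.
\end{proof}

\section{Homology of reduced free groups}\label{s5}

\subsection{Some preliminary results}
The graded Lie ring $\fg$ of $G=\RF_n$ is the free Lie ring on $x_1,\dots,x_n$, modulo the brackets in which a generator is repeated \cite[\S1]{Dar}. It is free abelian of finite rank, and is graded by the \emph{multidegree} $d\in\mathbb N^n$. We call $\sum d_i$ the \emph{weight}. Write $\fg=\fa_i\rtimes\fq_i$, where $\fa_i$ is the abelian ideal generated by $x_i$, and $\fq_i$ is generated by the other $x_l$. In multidegree $d$, the Chevalley--Eilenberg complex $\Lambda^*\fg$ is that of $\fq_i$ with coefficients in $\Lambda^{d_i}\fa_i$. Thus
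\begin{equation}\label{split}
H_k(\fg)_d=H_{k-d_i}(\fq_i;\Lambda^{d_i}\fa_i)_d .
\end{equation}

Choose a basis of $\fg$ made of iterated brackets, ordered by weight, and let $u_1,\dots,u_r\in G$ be the corresponding commutators. Every element of $G$ is uniquely a product $u_1^{k_1}\cdots u_r^{k_r}$. Killing $x_i$ shows that $A_i$ has as a basis the $u_t$ that involve $x_i$.

The surjection $U(\fg)\to\operatorname{gr}\Z[G]$ is rationally bijective \cite{Qui}, hence bijective, as $U(\fg)$ is torsion-free. So the ordered monomials in the $u_t-1$ of weight $<\ell$ form a basis of $\Z[G]/J^\ell$. Each of them has a multidegree. Products are put in order by the identities
\begin{align*}
uu'-1&=(u-1)+(u'-1)+(u-1)(u'-1),\\
(u'-1)(u-1)&=(u-1)(u'-1)+uu'(u'^{-1}u^{-1}u'u-1),
\end{align*}
and by the geometric series for $u^{-1}$. This never lowers any coordinate of the multidegree. Indeed, the commutator of $u_s$ and $u_t$ is trivial if they share a generator. Otherwise, it is a product of powers of basis elements that involve all generators of both. It also follows that the image of $J_i^m$ is spanned by the monomials with $d_i\ge m$.

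Let $\cF^\ell\mathbb B$ be the filtration induced by the powers of $J$. Fix $\ell>2n$ larger than all weights occurring in $\Lambda^*\fg$, and put $C=\mathbb B/\cF^\ell\mathbb B$. This complex has a finite basis, made of tensors of monomials. Its differential does not lower the multidegree. The part that preserves the multidegree is the bar complex of $U(\fg)$ in weights $<\ell$, into which $\Lambda^*\fg$ maps quasi-isomorphically by antisymmetrization.

The image of $D_i$ in $C$, still denoted by $D_i$, is spanned by the basis elements with $d_i\ge3$. We have $\mathbb B/D=C/D$, since $\cF^{2n+1}\mathbb B\subset D$. Let $C_i\subset C$ be the image of the bar complex of $A_i$. It is spanned by part of the basis, and its associated graded complex has homology $\Lambda^*\fa_i$.

\begin{lemma}
The complexes $C$ and $C_i$ compute $H_*(G)$ and $H_*(A_i)$.
\end{lemma}
\begin{proof}
Filter the bar resolution $E=\Z[G]\otimes\mathbb B$ by weight. Its standard contraction preserves the filtration. So $E/\cF^\ell E$ is a resolution of $\Z$, with coinvariants $\mathbb B/\cF^\ell\mathbb B$. As $\ell$ varies, $\{E_k/\cF^\ell\}$ is pro-isomorphic to $\{\Z[G]/J^\ell\otimes\mathbb B_k/\cF^\ell\}$. The Artin--Rees property of finitely generated nilpotent groups implies that $\{H_j(G;\Z[G]/J^\ell)\}$ is pro-zero for $j>0$ \cite{BD}. By the hyperhomology spectral sequence, $H_*(G)\to\{H_*(\mathbb B/\cF^\ell)\}$ is a pro-isomorphism. This tower is constant from our value of $\ell$ onwards, since the later graded pieces are acyclic. The same proof applies to $A_i$, whose induced filtration is cofinal with its augmentation filtration.
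\end{proof}

\subsection{Proof of Proposition \ref{theta}}
Put $E_i=C_i\cap D_i$. The graded homology of $C_i/E_i$ is $\Lambda^{\le2}\fa_i$, so $C_i/E_i$ has no homology in degrees $\ge3$. Hence
\[ \cR=H_4\Cone\big(\textstyle\bigoplus_i C_i\to C\big)=H_4\Cone\big(\bigoplus_i E_i\to C\big). \]
Projection to $C/D$ defines $\theta$. With $K=\Cone(\bigoplus_iE_i\to D)$, we have an exact sequence
\[ H_4(K)\to\cR\xrightarrow{\ \theta\ }\cH_n\to H_3(K). \]

A class $\omega=a\wedge b\wedge c\in\Lambda^3A_i$ is represented by the antisymmetrization $z\in E_i$ of $(a-1)\otimes(b-1)\otimes(c-1)$. The chain homotopy for conjugation by $g$ inserts $g-1$ in each position, with alternating signs, and conjugates the entries on one side of it. It sends $z$ into $D_i$. So cylinders are represented by cycles of $K$, and $\theta$ kills them. When $a,b,c$ are among the $u_t$, the leading term of $[x_l;\omega]$ is, up to sign, $x_l\wedge\omega$, with boundary $\operatorname{ad}(x_l)\omega$ in $\Lambda^3\fa_i$.

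Filter $K$ by multidegree. It suffices to show, for each graded piece $K_d$, that $H_3(K_d)=0$ and that $H_4(K_d)$ is generated by such leading terms. The piece $K_d$ is zero unless $d_i\ge3$ for some $i$, which we fix. It is then quasi-isomorphic to
\[ \Cone\Big(\bigoplus_{j\,:\,d_j\ge3}(\Lambda^{d_j}\fa_j)_d\to(\Lambda^*\fg)_d\Big). \]

The subcomplex formed by $(\Lambda^*\fg)_d$ and the summand $j=i$ is quasi-isomorphic to $(\Lambda^{\ge1}\fq_i\otimes\Lambda^{d_i}\fa_i)_d$. It has no homology in degrees $\le3$. Its $H_4$ vanishes unless $d_i=3$. In that case it is spanned by the classes $x_l\wedge\omega$, because the $x_l$ generate $\fq_i$.

The quotient complex is the sum of the $(\Lambda^{d_j}\fa_j)_d$ with $j\ne i$, placed in degrees $d_j+1\ge4$. Suppose that $d_j=3$. Since $x_j$ generates the $\fq_j$-module $\fa_j$, the group $\Lambda^3\fa_j$ is spanned by the elements $\operatorname{ad}(x_l)\omega$ together with $x_j\wedge\Lambda^2\fa_j$. The latter has degree at most $2$ in $x_i$, so it does not contribute in multidegree $d$. Thus the leading terms of cylinders of colour $j$ surject onto this summand. This proves both claims. \qed

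\subsection{Proof of Proposition \ref{values}}
The complex $C/D$ is filtered, with graded homology $H_*(\fg)_d$ for $d\le(2,\dots,2)$. Let $\fq$ be the reduced free Lie ring on three generators $x,y,z$. We use the differential
\[ \partial(v_1\wedge\dots\wedge v_k)=\sum_{s<t}(-1)^{s+t}[v_s,v_t]\wedge v_1\wedge\cdots\widehat{v_s}\cdots\widehat{v_t}\cdots\wedge v_k. \]

\begin{lemma}\label{three}
In multidegrees $\le(2,2,2)$, we have $\Lambda^k\fq=0$ for $k\ge5$, and $H_4(\fq)=0$. Moreover $H_4(\fq;\Z/2)_{(2,2,2)}\cong(\Z/2)^2$.
\end{lemma}
\begin{proof}
Five distinct basis elements have total weight at least $7$, and four have total weight at least $5$. In weight $5$, the group $\Lambda^4\fq$ is spanned by $x\wedge y\wedge z\wedge[x,y]$ and its permutations. These have distinct multidegrees and nonzero boundaries.

Now take $d=(2,2,2)$. The group $M=\fq_{(1,1,1)}$ is generated by $a=[[y,z],x]$, $b=[[z,x],y]$ and $c=[[x,y],z]$, with the single relation $a+b+c=0$. Put
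\[ e_x=[y,z]\wedge x,\quad e_y=[z,x]\wedge y,\quad e_z=[x,y]\wedge z,\quad t=[y,z]\wedge[x,y]\wedge[z,x]. \]
In this multidegree, $\Lambda^3\fq$ is the direct sum of $M\wedge e_x$, $M\wedge e_y$, $M\wedge e_z$ and $\Z t$. The group $\Lambda^4\fq$ is the direct sum of $M\wedge x\wedge y\wedge z$ and the span of $\xi_x=[x,y]\wedge[z,x]\wedge y\wedge z$ and its cyclic permutations $\xi_y,\xi_z$. For $w\in M$, we compute
\begin{align*}
\partial(w\wedge x\wedge y\wedge z)&=w\wedge(e_x+e_y+e_z),\\
\partial\xi_x&=-c\wedge e_y-b\wedge e_z-t,\\
\partial(\xi_y-\xi_x-c\wedge x\wedge y\wedge z)&=2(b\wedge e_z-c\wedge e_x),\\
\partial(\xi_z-\xi_y-a\wedge x\wedge y\wedge z)&=2(c\wedge e_x-a\wedge e_y).
\end{align*}
The boundaries in the first two lines, together with the halves of the last two, are linearly independent modulo $2$. So $\partial$ is injective on $\Lambda^4\fq$, and its kernel modulo $2$ has dimension $2$.
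\end{proof}

Lemma \ref{three} gives $\cH_n=0$ for $n\le3$. Now let $n=4$, and write $\fg=\fa\rtimes\fq$ with $\fa=\fa_4$. We record only the multidegree in $x,y,z$. Put $U=U(\fq)$. The map $U\to\fa$, $u\mapsto\operatorname{ad}(u)x_4$, is bijective in multidegrees without repetition, and zero in the others. So $\fa=U/\fr$, where $\fr$ is the sum of the components of $U$ with a repeated generator. We will use that $H_j(\fq;U\otimes T)=0$ for $j>0$ and any $\Z$-free module $T$.

\begin{lemma}\label{five}
If $d\le(2,2,2,2)$ and $d\neq(2,2,2,2)$, then $H_5(\fg)_d=0$.
\end{lemma}
\begin{proof}
By symmetry we may assume that $d_4\le1$. The case $d_4=0$ is Lemma \ref{three}. If $d_4=1$, then \eqref{split} identifies the group with a component of $H_4(\fq;\fa)=H_3(\fq;\fr)$. A factor in $\fr$ uses up both copies of one generator. So, in multidegrees $\le(2,2,2)$, the group $\Lambda^3\fq\otimes\fr$ has as a basis $y\wedge z\wedge[y,z]\otimes x^2$ and its two cyclic permutations. The boundary of the first contains the nonzero term $\pm\,y\wedge z\otimes[y,z]x^2$, and the other two boundaries have no component in $y\wedge z\otimes\fr$. By symmetry, the differential is injective.
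\end{proof}

It follows that $\cH_4$ contains the homology of the top filtration stage, namely
\[ H_4(\fg)_{(2,2,2,2)}=H_2(\fq;\Lambda^2\fa)_{(2,2,2)}. \]
From now on, $H_j(T)$ stands for $H_j(\fq;T)_{(2,2,2)}$.

\begin{lemma}\label{tensor}
We have $H_j(\fa\otimes\fa)=0$ for $j\ge3$.
\end{lemma}
\begin{proof}
Dimension shifting gives $H_j(\fa\otimes\fa)=H_{j-2}(\fr\otimes\fr)$ for $j\ge3$. In $\Lambda^k\fq\otimes\fr\otimes\fr$, each factor $\fr$ uses up one generator. So this group vanishes in multidegree $(2,2,2)$ for $k\ge2$, and it remains to show that the differential is injective for $k=1$. We may work rationally, since the chain groups are free.

A $1$-chain is a sum, over the six orderings $(x,y,z)$ of the generators, of terms
\[ z\otimes(x^2\otimes r'+r\otimes y^2),\qquad r\in\fr_{xxz},\ r'\in\fr_{yyz}, \]
where subscripts indicate multidegrees. Up to sign, such a term has boundary
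\[ zx^2\otimes r'+r\otimes zy^2+x^2\otimes zr'+zr\otimes y^2 . \]
No other ordering contributes to $\fr_{xxz}\otimes\fr_{yyz}$. For a cycle, we therefore have $r=k_{xyz}\,zx^2$ and $r'=-k_{xyz}\,zy^2$ for some scalar $k_{xyz}$. The component of the total boundary in $\fr_{xx}\otimes\fr_{yyzz}$ is then
\[ -x^2\otimes(k_{xyz}\,z^2y^2+k_{xzy}\,y^2z^2). \]
We have $z^2y^2=y^2z^2-4yz[y,z]+2[y,z]^2$, so $z^2y^2$ and $y^2z^2$ are linearly independent by the Poincar\'e--Birkhoff--Witt theorem. Hence all the scalars vanish.
\end{proof}

Let $\mathrm{Div}^2\fa\subset\fa\otimes\fa$ be the submodule of symmetric tensors, and let $S^2\fa$ be the symmetric square. There are exact sequences of $\fq$-modules
\begin{gather*}
0\to\mathrm{Div}^2\fa\to\fa\otimes\fa\to\Lambda^2\fa\to0,\\
0\to S^2\fa\to\mathrm{Div}^2\fa\to T\to0,\\
0\to\Lambda^2\fa\to\fa\otimes\fa\to S^2\fa\to0.
\end{gather*}
Here $T\cong\fa/2\fa$ is spanned by the classes of the tensors $u\otimes u$. The action of $\fq$ on $T$ is trivial, since $qu\otimes u+u\otimes qu$ comes from $S^2\fa$. In particular, $x_4\otimes x_4$ spans a summand $\Z/2$ of $T$, of multidegree $(0,0,0)$. By Lemma \ref{three}, $H_4(T)$ contains $(\Z/2)^2$.

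By Lemma \ref{three} again, $H_5(\Lambda^2\fa)=0$. The first sequence and Lemma \ref{tensor} then give $H_4(\mathrm{Div}^2\fa)=0$. So the second sequence gives an injection $H_4(T)\to H_3(S^2\fa)$. The third sequence and Lemma \ref{tensor} give an injection $H_3(S^2\fa)\to H_2(\Lambda^2\fa)$. Altogether,
\[ (\Z/2)^2\subset H_4(T)\hookrightarrow H_2(\Lambda^2\fa)\hookrightarrow\cH_4, \]
which proves Proposition \ref{values}. \qed

\begin{thebibliography}{99}
\bibitem{AMY} B.~Audoux, J.-B.~Meilhan, A.~Yasuhara, \emph{Milnor-type invariants for surface-links and cut-diagrams}, arXiv:2109.14578.
\bibitem{AMY2} B.~Audoux, J.-B.~Meilhan, A.~Yasuhara, \emph{Higher order Kirk invariants of link maps}, arXiv:2311.03015.
\bibitem{BT} A.~Bartels, P.~Teichner, \emph{All two dimensional links are null homotopic}, Geom. Topol. 3 (1999), 235--252.
\bibitem{BPT} M.~Borodzik, M.~Powell, P.~Teichner, \emph{Link concordance implies link homotopy}, arXiv:2503.04348.
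\bibitem{BK} A.~K.~Bousfield, D.~M.~Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.
\bibitem{BD} K.~S.~Brown, E.~Dror, \emph{The Artin--Rees property and homology}, Israel J. Math. 22 (1975), 93--109.
\bibitem{Coc} T.~D.~Cochran, \emph{Link concordance invariants and homotopy theory}, Invent. Math. 90 (1987).
\bibitem{COT} T.~D.~Cochran, K.~E.~Orr, P.~Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003).
\bibitem{Dar} J.~Darn\'e, \emph{Milnor invariants of braids and welded braids up to homotopy}, arXiv:1904.10677.
\bibitem{FT} M.~H.~Freedman, P.~Teichner, \emph{4-manifold topology I: subexponential groups}, Invent. Math. 122 (1995).
\bibitem{Hir} M.~W.~Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. 93 (1959).
\bibitem{IO} K.~Igusa, K.~E.~Orr, \emph{Links, pictures and the homology of nilpotent groups}, Topology 40 (2001).
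\bibitem{Kirk} P.~Kirk, \emph{Link maps in the four sphere}, Lecture Notes in Math. 1350, Springer, 1988.
\bibitem{Mar} L.~Mar\v{c}i\v{c}, \emph{Quandle link-homotopy invariants of surfaces}, arXiv:2612.09001.
\bibitem{Mil} J.~Milnor, \emph{Link groups}, Ann. of Math. 59 (1954), 177--195.
\bibitem{Orr} K.~E.~Orr, \emph{Homotopy invariants of links}, Invent. Math. 95 (1989).
\bibitem{Qui} D.~Quillen, \emph{On the associated graded ring of a group ring}, J. Algebra 10 (1968).
\bibitem{Sato} N.~Sato, \emph{Cobordisms of semi-boundary links}, Topology Appl. 18 (1984).
\bibitem{ST} R.~Schneiderman, P.~Teichner, \emph{The group of disjoint 2-spheres in 4-space}, Ann. of Math. 190 (2019).
\bibitem{Sta} J.~Stallings, \emph{Homology and central series of groups}, J. Algebra 2 (1965).
\bibitem{Sti} S.~Stirling, \emph{Three-component link homotopy}, arXiv:2307.08836.
\bibitem{Tei} P.~Teichner, \emph{Symmetric surgery and boundary link maps}, Math. Ann. 312 (1998).
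\end{thebibliography}

\end{document}
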